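\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Asymmetric capillary-gravity waves:\\ bifurcation from flat water and global continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the irrotational water wave problem with gravity and surface tension in finite depth has steady periodic solutions of arbitrarily small amplitude and bounded wavelength whose surface has no vertical axis of symmetry. This answers a question left open by M\ae hlen and Seth, who found such waves for a model equation. The waves bifurcate at a $2:5$ resonance, where the kernel is four-dimensional. The main difficulty is to find a depth at which a sixth-order interaction coefficient vanishes. We do so by showing, with exact arithmetic, that it has opposite signs in shallow and in deep water. We then prescribe a ray of complex amplitudes, regard gravity, surface tension and depth as unknowns, and continue the waves globally. The choice of ray keeps them asymmetric along the entire continuum. We also show that no $1:n$ resonance produces small asymmetric waves, at any finite depth.
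\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Periodic travelling water waves are almost always constructed in spaces of even functions. For irrotational waves with surface tension, computations going back to Zufiria \cite{Z3} indicate that this misses solutions with no reflection symmetry. It has been an open question whether such waves can bifurcate from flat water. M\ae hlen and Seth \cite{MS} showed that they do for the capillary-gravity Whitham equation, and Seth \cite{S} took up the question for the Euler equations, leaving the finite-depth case unresolved. In this paper we show that the answer is yes, and we follow the resulting waves beyond the perturbative regime.

We consider a two-dimensional steady irrotational flow in a domain $\Omega$, periodic in $x$, lying between the bed $\{y=0\}$ and a free surface $\Gamma$. The surface need not be a graph. The stream function satisfies
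\begin{equation}\label{eq:euler}
\begin{aligned}
\Delta\psi&=0 &&\text{in }\Omega,\\
\psi&=0 &&\text{on }y=0,\\
\psi&=d &&\text{on }\Gamma,\\
\tfrac12|\nabla\psi|^2+gy-\sigma\kappa&=\tfrac12+gd &&\text{on }\Gamma,
\end{aligned}
\end{equation}
where $\kappa$ is the curvature of $\Gamma$, counted positive at troughs. The \emph{flat state} is the solution $\psi=y$ of depth $d$ and unit speed. We choose the unit of length so that the velocity potential changes by $2\pi$ over one period. This leaves three dimensionless parameters,
\[
\lambda=(g,\sigma,d)\in(0,\infty)^3,
\]
which measure gravity, surface tension and depth. A solution is called \emph{symmetric} if $\Gamma$ is invariant under reflection in some vertical line, and \emph{asymmetric} otherwise.

\subsection{Problem formulation and main results}

The linearisation of \eqref{eq:euler} at the flat state has a solution with wave number $k$ when
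\begin{equation}\label{eq:disp}
\ell_\lambda(k):=\Big(\frac gk+\sigma k\Big)\tanh(kd)-1
\end{equation}
vanishes. Given coprime integers $0<m<n$ and a depth $d$, there is exactly one triple $\lambda(d)=(g(d),\sigma(d),d)$ for which both $m$ and $n$ are roots. We call this an $m:n$ resonance. Our results are the following.
\begin{itemize}
\item There is a depth $d_*$ such that asymmetric waves bifurcate from the flat state at the $2:5$ resonance $\lambda(d_*)$. The ratio of the two amplitudes can be prescribed freely, as can any relative phase that is incompatible with symmetry; see Theorem~\ref{thm:local}.
\item For each such choice there is a global path-connected set of asymmetric waves issuing from a flat state. It contains a sequence along which the surface speed or a parameter degenerates, contact occurs, or the waves converge to a different solution in which both modes are absent; see Theorem~\ref{thm:global}.
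\item At a $1:n$ resonance, the setting of Wilton ripples, all small waves are symmetric. This holds for every $n\ge2$ and every $d>0$; see Theorem~\ref{thm:sym}.
\end{itemize}
We know of no earlier proof that asymmetric waves of bounded wavelength bifurcate from flat water for \eqref{eq:euler}, and of no earlier global continuation of such waves. The proofs use no numerical computation.

\paragraph{Amplitudes as parameters.}
We take our strategy from Hilder, To and Wahl\'en \cite{HTW}, who continued doubly periodic waves globally from a two-dimensional kernel. Their idea is to make the physical parameters unknowns, to restrict the kernel amplitudes to a ray, and to continue along that ray. Here the amplitudes $z_1,z_2$ of the modes $m,n$ are complex, and we set $(z_1,z_2)=r\hat z$ with
\begin{equation}\label{eq:ray}
\Im\big(\hat z_1^{\,n}\,\overline{\hat z_2}^{\,m}\big)\ne0 .
\end{equation}
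For a symmetric wave the product $z_1^n\bar z_2^m$ is real. Hence \eqref{eq:ray} forces asymmetry for all $r>0$, however large the wave. Four real amplitudes are prescribed, and there are only three physical parameters. The count is restored by a conservation law, which makes one equation redundant.

\paragraph{Local bifurcation analysis.}
Two of the three parameters are used to keep the modes in resonance. The remaining equation has the form $\varphi_{m,n}(d)+O(r)=0$, where $\varphi_{m,n}$ is an interaction coefficient of order $m+n-1$. This structure was identified in \cite{MS,S}. What has been missing for the Euler equations is a zero of one of these coefficients. We prove that $\varphi_{2,5}$ is positive for small $d$ and negative for large $d$.

\paragraph{Global bifurcation analysis.}
The continuation in \cite{HTW} starts from an invertible linearisation along the local curve. We do not know that $\varphi_{2,5}$ has a simple zero, so we cannot verify this. However, after the change of parameters the sign change gives an odd Leray--Schauder degree, and that is enough.

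\subsection{Related results}

Symmetric waves at resonances were constructed by Reeder and Shinbrot \cite{RS} and by Toland and Jones \cite{TJ}; see also the monograph \cite{OS}. For gravity waves, monotonicity between crests and troughs implies symmetry, even with vorticity \cite{CEW}. Zufiria found asymmetric waves numerically, both without \cite{Z1,Z2} and with \cite{Z3} surface tension. Further computations for the full capillary-gravity problem are in \cite{SS,GWV}.

The closest earlier work is \cite{MS,S}. The pair $(2,5)$, and the plan of comparing signs at the two ends of a parameter interval, both come from the analysis of the Whitham equation in \cite{MS}. Seth \cite{S} extended the criterion to a class of equations, obtained a non-existence result in infinite depth, and suggested that finite depth should behave differently. The general reduction in Lemma~\ref{lem:red} is a version of theirs. The sign computations in Appendix~\ref{app} and the global theory are our contribution.

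With vorticity more is known. Kozlov and Lokharu \cite{KL} obtained non-symmetric waves with critical layers. Recently Wang, Yan and Zhou \cite{WYZ} constructed asymmetric periodic waves in finite depth, with or without surface tension, by concentrating vorticity near an asymmetric configuration of three vortices. These constructions rely on the vorticity. In the irrotational case, Buffoni, Groves and Toland \cite{BGT} found many multi-pulse solitary waves for Bond and Froude numbers near $1/3$ and $1$. That is a long-wave regime, whereas the wavelengths here stay bounded as the amplitude tends to zero.

\subsection{Outline}

Section~\ref{sec:ref} reduces \eqref{eq:euler} to an equation of the form `identity plus compact' in which the amplitude is the only parameter. Sections~\ref{sec:loc} and~\ref{sec:glob} contain the local and global theory, and Section~\ref{sec:disc} lists what remains open. The signs of the interaction coefficients are determined in Appendix~\ref{app}.

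\section{Reformulation of the problem}\label{sec:ref}

\subsection{Conformal variables}

We use the variables of Levi-Civita. Let $H^j$ be the Sobolev space of real $2\pi$-periodic functions of $s$, and write $\tau=\sum_k\tau_ke^{iks}$. Put
\[
D=-i\partial_s,\qquad T=\tanh(dD),\qquad K=\frac{\tanh(dD)}{D},
\]
with $K1=d$. For $\tau\in H^1$ define
\[
\theta=iT\tau,\qquad w=K(e^\tau\cos\theta-1),
\]
and
\begin{equation}\label{eq:E}
\E(\tau,\lambda)=\sigma DT\tau-\sinh\tau+ge^\tau w .
\end{equation}
The map $\E\colon H^1\times(0,\infty)^3\to L^2$ is real-analytic and commutes with translations and reflections of $s$. It vanishes at $\tau=0$, and its derivative there is $\ell_\lambda(D)$, where $\ell_\lambda(0)=gd-1$.

On the strip $0\le\Im\zeta\le d$ set
\[
F(\zeta)=\sum_k\frac{\tau_ke^{ik\zeta}}{\cosh(kd)},\qquad Z(\zeta)=\int_0^\zeta e^{F}.
\]
Then $F$ is real on the lower boundary and equals $\tau+i\theta$ on the upper one. Also $Z(\zeta+2\pi)=Z(\zeta)+L$ with $L>0$. The function $\Im Z$ is periodic and harmonic, vanishes on the lower boundary, and has vertical derivative $\Re e^F$. Therefore
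\begin{equation}\label{eq:w}
\Im Z(s+id)=d+w(s),\qquad w'=e^\tau\sin\theta .
\end{equation}
We call $(\tau,\lambda)$ \emph{admissible} if
\[
\delta(\tau,d):=\min\Big\{\min_s\,(d+w),\ \inf_{s\ne s'}\frac{|Z(s+id)-Z(s'+id)|}{|s-s'|}\Big\}>0 .
\]
The difference quotient is an average of $e^{\tau+i\theta}$, so $\delta$ is continuous and admissibility is an open condition. If $\tau$ is small, it is admissible and the curve $Z(\,\cdot+id)$ is a graph.

\begin{lemma}\label{lem:phys}
Let $(\tau,\lambda)$ be admissible and $\E(\tau,\lambda)=0$. Then $\tau$ is smooth, $Z$ maps the strip conformally onto an $L$-periodic domain $\Omega$, and $\psi=\Im Z^{-1}$ solves \eqref{eq:euler} with surface speed $e^{-\tau}$. This solution is symmetric if and only if a translate of $\tau$ is even. In particular, it is asymmetric if $\Im(\tau_m^{\,n}\bar\tau_n^{\,m})\ne0$.
\end{lemma}

\begin{proof}
If $\tau\in H^j$ with $j\ge1$, the equation gives $DT\tau\in H^j$, so $\tau\in H^{j+1}$. Thus $\tau$ is smooth. Regard $e^{2\pi iZ/L}$ as a function of $e^{i\zeta}$ on an annulus. By admissibility it maps the two boundary circles injectively onto disjoint Jordan curves, each winding once around the origin. The argument principle then shows that $Z$ is a conformal bijection onto the region between the bed and $\Gamma=Z(\R+id)$.

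On $\Gamma$ we have $|\nabla\psi|=e^{-\tau}$ and $\kappa=e^{-\tau}\theta'=-e^{-\tau}DT\tau$. Together with \eqref{eq:w}, this shows that the last equation in \eqref{eq:euler} is $e^{-\tau}\E=0$.

A reflection of $\Omega$ in a vertical line is conjugated by $Z$ to an anticonformal automorphism of the strip that preserves each boundary line and exchanges the two ends. Such a map has the form $\zeta\mapsto2s_0-\bar\zeta$, so $\tau=\log|Z'|$ is even about $s_0$. Conversely, if $\tau$ is even about $s_0$, then $\theta$ is odd about $s_0$ and $\Gamma$ is symmetric. In that case every $\tau_ke^{iks_0}$ is real, and hence so is $\tau_m^{\,n}\bar\tau_n^{\,m}$.
\end{proof}

\subsection{A conservation law}

\begin{lemma}\label{lem:cons}
For every $\tau\in H^1$ and every $\lambda$,
\[
\int_0^{2\pi}\E(\tau,\lambda)\sin\theta\,ds=0 .
\]
Consequently, if $\tau$ is not constant and $\E+\mu\sin\theta=0$ for some $\mu\in\R$, then $\mu=0$.
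\end{lemma}

\begin{proof}
We have $DT\tau\,\sin\theta=(\cos\theta)'$ and $e^\tau w\sin\theta=ww'$. The mean of $e^{\pm F}$ is the same on all horizontal lines and is real on the lower boundary. Hence $e^{\pm\tau}\sin\theta$ has mean zero, and so does $\sinh\tau\sin\theta$. This proves the identity.

The augmented equation now gives $\mu\int\sin^2\theta=0$. If $\sin\theta\equiv0$, then $\theta$ is constant, and hence so is $\tau$.
\end{proof}

Adding a parameter $\mu$ that is forced to vanish is a standard device for periodic orbits of conservative systems; see for instance \cite{MA}.

\subsection{Final reformulation}

Fix coprime $0<m<n$ and $\hat z\in\C^2$ satisfying \eqref{eq:ray}. Let
\[
\tilde H=\{\tau\in H^1:\tau_m=\tau_n=0\},\qquad \hat\tau=2\Re(\hat z_1e^{ims}+\hat z_2e^{ins}).
\]
Our unknown is $\xi=(\tilde\tau,\lambda,\mu)\in\tilde H\times(0,\infty)^3\times\R$, and our parameter is $r\in\R$. Define
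\begin{equation}\label{eq:G}
\G(\xi,r)=\sigma^{-1}(1+|D|)^{-1}\big(\E(\tau,\lambda)+\mu\sin\theta\big),\qquad \tau=r\hat\tau+\tilde\tau .
\end{equation}
By Lemmas~\ref{lem:phys} and~\ref{lem:cons}, every admissible zero of $\G$ with $r>0$ has $\mu=0$ and is an asymmetric wave. We identify $\R^4$ with the span of the modes $\pm m,\pm n$, so that both $\xi$ and $\G(\xi,r)$ lie in $H^1$.

\begin{lemma}\label{lem:comp}
\begin{enumerate}
\item[(a)] The map $\G$ is real-analytic. The map $(\xi,r)\mapsto\G(\xi,r)-\xi$ is compact on bounded sets on which $\lambda$ stays in a compact subset of $(0,\infty)^3$.
\item[(b)] A set of solutions of $\E=0$ on which $\|\tau\|_\infty$ is bounded, and $\lambda$ stays in a compact subset of $(0,\infty)^3$, is relatively compact in $H^1\times(0,\infty)^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write
\[
\G=\tau+(1+|D|)^{-1}\Big[(DT-|D|-1)\tau+\sigma^{-1}\big(-\sinh\tau+ge^\tau w+\mu\sin\theta\big)\Big].
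\]
The bracket is bounded in $H^1$ on the sets in (a). Hence $\G-\tau$ is bounded in $H^2$, while $\tau-\xi$ has finite-dimensional range. This proves (a).

In (b), $e^\tau\cos\theta$ is bounded in $L^\infty$, so $w$ is bounded in $H^1$. The equation bounds $DT\tau$ in $L^2$, and thus $\tau$ and $\theta$ in $H^1$. A second use of the equation bounds $\tau$ in $H^2$.
\end{proof}

\section{Local bifurcation}\label{sec:loc}

We first describe the resonances. For $q\ge0$ put
\[
N(q)=\sqrt q\coth(d\sqrt q)=\frac1d+\frac2d\sum_{j\ge1}\frac{q}{q+(j\pi/d)^2}.
\]
This function is strictly increasing and strictly concave, and
\begin{equation}\label{eq:chord}
\ell_\lambda(k)=\frac{\tanh(kd)}k\big(g+\sigma k^2-N(k^2)\big).
\end{equation}
Thus $\ell_\lambda(m)=\ell_\lambda(n)=0$ means that $g+\sigma q$ is the chord of $N$ through $q=m^2$ and $q=n^2$. This determines analytic functions $g(d)>1/d$ and $0<\sigma(d)<N'(0)=d/3$. In particular, the Bond number $\sigma/(gd^2)$ lies in $(0,1/3)$. By concavity,
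\begin{equation}\label{eq:signs}
\ell_{\lambda(d)}(k)<0\ \text{ for } m<|k|<n,\qquad \ell_{\lambda(d)}(k)>0\ \text{ for } |k|<m\text{ or }|k|>n .
\end{equation}

Next we define the interaction coefficient. Consider the finite-dimensional algebra
\[
\mathcal A=\R[X,Y]/(X^{n+1},Y^m),\qquad D(X^iY^j)=(im-jn)X^iY^j,
\]
in which $X$ and $Y$ stand for $e^{ims}$ and $e^{-ins}$. We call $im-jn$ the frequency of $X^iY^j$. Functions of $D$ act diagonally. Reading $\cos\theta$ as $\cosh(T\tau)$, formula \eqref{eq:E} defines a polynomial map on the elements of $\mathcal A$ without constant term.

Since $m$ and $n$ are coprime, no non-constant monomial has frequency zero. The only monomials with frequency $\pm m$ or $\pm n$ are $X$, $Y$ (which is zero if $m=1$) and $X^nY^{m-1}$. Solving degree by degree and using \eqref{eq:signs}, we find $\tau=X+Y+(\text{terms of degree}\ge2)$ and a number $\varphi_{m,n}(d)$ such that
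\begin{equation}\label{eq:phi}
\E(\tau,\lambda(d))=\varphi_{m,n}(d)\,X^nY^{m-1}.
\end{equation}
The element $\tau$ is unique up to a multiple of $X^nY^{m-1}$, which does not affect the left-hand side. So $\varphi_{m,n}$ is well defined, and it is analytic on $(0,\infty)$.

\begin{proposition}\label{prop:sign}
\begin{enumerate}
\item[(a)] $\varphi_{1,n}(d)>0$ for all $n\ge2$ and $d>0$.
\item[(b)] $\varphi_{2,5}(d)>0$ for all sufficiently small $d$.
\item[(c)] $\varphi_{2,5}(d)\to-2626045/144$ as $d\to\infty$.
\end{enumerate}
\end{proposition}

The proof is given in Appendix~\ref{app}. It follows that $\varphi_{2,5}$ has finitely many zeros and changes sign at one of them at least.

We now carry out a Lyapunov--Schmidt reduction. Let $I\subset(0,\infty)$ be a compact interval, let $z=(z_1,z_2)\in\C^2$, and write
\[
\tau=2\Re(z_1e^{ims}+z_2e^{ins})+\tilde\tau,\qquad \omega=z_1^n\bar z_2^m .
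\]

\begin{lemma}\label{lem:red}
For $d$ near $I$, for $(\lambda,\mu)$ near $(\lambda(d),0)$ and for small $z$, there is a unique small $\tilde\tau\in\tilde H$ such that
\[
\E(\tau,\lambda)+\mu\sin\theta=2\Re(B_1e^{ims}+B_2e^{ins})
\]
for some $B_1,B_2\in\C$. The functions $\tilde\tau$, $B_1$, $B_2$ are real-analytic in $(z,\lambda,\mu)$, with $\tilde\tau=O(|z|^2)$ and
\begin{equation}\label{eq:B}
\begin{aligned}
B_1&=z_1\big(\ell_\lambda(m)+i\mu\tanh(md)\big)+O(|z|^2),\\
B_2&=z_2\big(\ell_\lambda(n)+i\mu\tanh(nd)\big)+O(|z|^2).
\end{aligned}
\end{equation}
For $\mu=0$ we have
\begin{equation}\label{eq:Phi}
\Im(\bar z_2B_2)=\big(\varphi_{m,n}(d)+O(|z|+|\lambda-\lambda(d)|)\big)\Im\omega .
\end{equation}
\end{lemma}

\begin{proof}
The derivative of the left-hand side at $\tau=0$ is the multiplier $\ell_\lambda(k)+i\mu\tanh(kd)$. By \eqref{eq:signs}, its modulus is at least $c(1+|k|)$ for integers $k\ne\pm m,\pm n$, uniformly in the stated parameter range. The analytic implicit function theorem gives everything except \eqref{eq:Phi}.

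Let $\mu=0$. By uniqueness, the reduction commutes with the translations $z\mapsto(e^{ima}z_1,e^{ina}z_2)$ and with the reflection $z\mapsto\bar z$. Hence $\bar z_2B_2$ is a convergent power series with real coefficients in the invariant monomials
\[
|z_1|^{2a}|z_2|^{2b}\omega^j,\qquad |z_1|^{2a}|z_2|^{2b}\bar\omega^j .
\]
The monomial $\bar\omega$ itself does not occur, because it is not divisible by $\bar z_2$. Since $|\Im\omega^j|\le j|\omega|^{j-1}|\Im\omega|$, we obtain
\[
\Im(\bar z_2B_2)=(c(\lambda)+O(|z|))\Im\omega,
\]
where $c(\lambda)$ is the coefficient of $z_1^n\bar z_2^{m-1}$ in $B_2$.

To identify $c$, expand $\tau$ in $z_1,\bar z_1,z_2,\bar z_2$ and keep the terms that contain only $z_1$ and $\bar z_2$. By translation equivariance they form a power series in $X=z_1e^{ims}$ and $Y=\bar z_2e^{-ins}$. When $\lambda=\lambda(d)$, its image in $\mathcal A$ satisfies \eqref{eq:phi} with $c(\lambda(d))$ on the right. Thus $c(\lambda(d))=\varphi_{m,n}(d)$.
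\end{proof}

\begin{theorem}\label{thm:sym}
If $\varphi_{m,n}(d)\neq0$, then every solution of $\E=0$ sufficiently close to $(0,\lambda(d))$ in $H^1\times\R^3$ is symmetric. In particular, this is true at every $1:n$ resonance.
\end{theorem}

\begin{proof}
Such a solution has $B_2=0$, so $\omega$ is real by \eqref{eq:Phi}. As $m$ and $n$ are coprime, some translation makes both $z_1$ and $z_2$ real. Then $\tilde\tau$ is even by uniqueness, and Lemma~\ref{lem:phys} applies. The last statement follows from Proposition~\ref{prop:sign}(a).
\end{proof}

From now on $(m,n)=(2,5)$ and $\varphi=\varphi_{2,5}$. We choose $I=[d_-,d_+]$ so that all zeros of $\varphi$ lie in its interior. Then $\varphi(d_-)>0>\varphi(d_+)$. For small $\varepsilon>0$ define the tube
\[
\mathcal N=\big\{\xi:\ d_-<d<d_+,\ \|\tilde\tau\|_{H^1}<\varepsilon,\ |g-g(d)|+|\sigma-\sigma(d)|+|\mu|<\varepsilon\big\}.
\]

\begin{proposition}\label{prop:scalar}
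Fix $\hat z$ satisfying \eqref{eq:ray}. There are $\varepsilon,r_0>0$ and analytic functions $\xi(d,r)$ and $\chi(d,r)$, defined near $I\times[0,r_0]$, with the following properties.
\begin{enumerate}
\item[(a)] $\xi(d,0)=(0,\lambda(d),0)$, and $\chi(d,0)$ is $\varphi(d)$ times a nowhere vanishing function.
\item[(b)] For $0<r\le r_0$, the zeros of $\G(\cdot,r)$ in $\overline{\mathcal N}$ are the points $\xi(d,r)$ with $d\in I$ and $\chi(d,r)=0$. None of them lies on $\partial\mathcal N$.
\item[(c)] For $0<r\le r_0$, the Leray--Schauder degree $\deg(\G(\cdot,r),\mathcal N,0)$ is odd.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $z=r\hat z$ in Lemma~\ref{lem:red} and let $\beta_j=B_j/(r\hat z_j)$. These functions are analytic up to $r=0$, and \eqref{eq:B} gives
\[
\beta_1=\ell_\lambda(2)+i\mu\tanh(2d)+O(r),\qquad \beta_2=\ell_\lambda(5)+i\mu\tanh(5d)+O(r).
\]
At $r=0$, the map $(g,\sigma,\mu)\mapsto(\Re\beta_1,\Re\beta_2,\Im\beta_2)$ is affine and invertible. We may therefore solve
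\begin{equation}\label{eq:three}
\Re\beta_1=0,\qquad\beta_2=0
\end{equation}
uniquely for $(g,\sigma,\mu)$ as analytic functions of $(d,r)$. This defines $\xi(d,r)$, and $\lambda=\lambda(d)+O(r)$ there.

Let $\hat\omega=\hat z_1^{\,5}\overline{\hat z_2}^{\,2}$. Using \eqref{eq:Phi} for the value of $\Im\beta_2$ at $\mu=0$, we find
\[
0=\Im\beta_2=r^5\,\frac{\Im\hat\omega}{|\hat z_2|^2}\big(\varphi(d)+O(r)\big)+\mu\big(\tanh(5d)+O(r)\big).
\]
Hence $\mu=r^5\chi(d,r)$, where $\chi$ is analytic and
\[
\chi(d,0)=-\frac{\Im\hat\omega}{|\hat z_2|^2\tanh(5d)}\,\varphi(d).
\]
This proves (a).

It remains to treat the equation $\Im\beta_1=0$. At $\xi(d,r)$ we have
\[
\E+\mu\sin\theta=r(\Im\beta_1)\,e_0,\qquad e_0:=2\Re(i\hat z_1e^{2is}).
\]
The second Fourier coefficient of $\sin\theta$ is $ir\hat z_1\tanh(2d)+O(r^2)$. Multiplying by $\sin\theta$ and using Lemma~\ref{lem:cons}, we get
\[
4\pi r^2|\hat z_1|^2\big(\tanh(2d)+O(r)\big)\Im\beta_1=\mu\int_0^{2\pi}\sin^2\theta\,ds .
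\]
So for small $r>0$, the quantity $\Im\beta_1$ is a positive multiple of $\chi$. After decreasing $r_0$, the values $\chi(d_\pm,r)$ are non-zero and of opposite signs, and $\xi(d,r)$ stays away from the lateral boundary of $\mathcal N$. This proves (b).

For (c), fix $r$. The points of $\overline{\mathcal N}$ at which $\G\in\R e_0$ are exactly the points $\xi(d,r)$. There $\G=\gamma(d)e_0$, where $\gamma$ is a positive multiple of $\chi$. By the two applications of the implicit function theorem, the derivative of $\G$ modulo $\R e_0$ with respect to $(\tilde\tau,g,\sigma,\mu)$ is invertible at these points. Consequently, $te_0$ is a regular value of $\G(\cdot,r)$ in $\mathcal N$ whenever $t$ is a regular value of $\gamma$.

Choose such a $t$ close to zero. The degrees at $0$ and at $te_0$ agree. The latter is congruent modulo $2$ to the number of solutions of $\gamma(d)=t$ in $I$. This number is odd, because $\gamma(d_-)\gamma(d_+)<0$.
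\end{proof}

We can now state the existence result.

\begin{theorem}\label{thm:local}
There is a depth $d_*>0$ with the following property. For every $\hat z\in\C^2$ with $\Im(\hat z_1^{\,5}\overline{\hat z_2}^{\,2})\ne0$ there are $r_0>0$ and a continuous curve $[0,r_0]\ni r\mapsto(\tau^r,\lambda^r)$ of admissible solutions of $\E=0$ such that
\[
(\tau^0,\lambda^0)=(0,\lambda(d_*)),\qquad(\tau^r_2,\tau^r_5)=r\hat z,\qquad\tau^r=r\hat\tau+O(r^2)\ \text{ in }H^1 .
\]
For $r>0$ the corresponding solution of \eqref{eq:euler} is asymmetric and its surface is a smooth graph. As $r\to0$, its period tends to $2\pi$ and its surface elevation is
\[
w(s)=2r\Re\Big(\hat z_1\frac{\tanh(2d_*)}2e^{2is}+\hat z_2\frac{\tanh(5d_*)}5e^{5is}\Big)+o(r).
\]
Any point at which $\varphi$ changes sign can be taken as $d_*$.
\end{theorem}

\begin{proof}
The function $\chi(\cdot,0)$ is analytic and not identically zero. Apply the Weierstrass preparation theorem and Puiseux's theorem at each of its zeros. After decreasing $r_0$, the set $\{\chi=0\}$ in $I\times(0,r_0]$ is then a finite union of disjoint graphs $d=d_j(r)$. Each $d_j$ is continuous on $[0,r_0]$, and $\varphi(d_j(0))=0$.

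If $\varphi$ changes sign at $d_*$, the intermediate value theorem shows that $d_j(0)=d_*$ for some $j$. The curve $r\mapsto\xi(d_j(r),r)$ has the stated properties by Proposition~\ref{prop:scalar} and Lemmas~\ref{lem:phys} and~\ref{lem:red}.
\end{proof}

\begin{remark}
Any given positive values of the dimensional gravity and surface tension are obtained by a choice of units of length and time. Thus, for a given liquid, the theorem provides a depth and a wavelength near which there are arbitrarily small asymmetric waves.
\end{remark}

\section{Global bifurcation}\label{sec:glob}

We keep $\hat z$ fixed and continue in $r$. Let $\mathcal S$ be the set of admissible zeros $(\xi,r)$ of $\G$ with $r>0$. Since $\mu=0$ on $\mathcal S$, we also regard its elements as pairs $(\tau,\lambda)$. The finitely many arcs $r\mapsto(\xi(d_j(r),r),r)$, $0<r\le r_0$, from the preceding proof will be called the \emph{local arcs}.

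\begin{theorem}\label{thm:global}
Let $\Im(\hat z_1^{\,5}\overline{\hat z_2}^{\,2})\ne0$. There is a path-connected set $\mathcal C(\hat z)\subset\mathcal S$ that contains a local arc, so that its closure contains a flat state $(0,\lambda(d))$ with $\varphi(d)=0$. Every element of $\mathcal C(\hat z)$ is a smooth asymmetric solution of \eqref{eq:euler}. Moreover, $\mathcal C(\hat z)$ contains a sequence along which at least one of the following holds:
\begin{enumerate}
\item[(i)] $\|\tau\|_\infty\to\infty$, that is, the surface speed approaches zero or infinity somewhere;
\item[(ii)] one of $g$, $\sigma$, $d$ tends to zero or infinity;
\item[(iii)] $\delta\to0$, and the surfaces converge to a smooth curve that touches itself or the bed;
\item[(iv)] the solutions converge to an admissible solution with $\tau_2=\tau_5=0$ that is not one of the $2:5$ resonant flat states $(0,\lambda(d))$, $d>0$.
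\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:comp}(a), $\G$ is an analytic Fredholm map. A Lyapunov--Schmidt reduction shows that $\mathcal S$ is locally homeomorphic to a finite-dimensional real-analytic set. Such sets can be triangulated \cite{L}. Hence the components of $\mathcal S$ are open in $\mathcal S$ and path-connected.

Let $\mathcal C$ be the union of the finitely many components that contain local arcs, and let
\[
\mathcal S_{\rm loc}=\mathcal S\cap\big(\mathcal N\times(0,r_0)\big).
\]
This set is open in $\mathcal S$ and consists of the local arcs without their endpoints. We claim that $\mathcal C\setminus\mathcal S_{\rm loc}$ is not compact. The argument is of the type introduced by Rabinowitz \cite{R}, and we refer to \cite{Dei} for the properties of the degree.

Suppose that the set is compact. Then $r>r_1$ on it for some $r_1\in(0,r_0)$. The set $\mathcal C\cap\{r\ge r_1\}$ is compact, and it is both open and closed in $\mathcal S\cap\{r\ge r_1\}$. It therefore has a bounded neighbourhood $\mathcal V$, relatively open in $\{r\ge r_1\}$, such that
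\begin{itemize}
\item all points of $\overline{\mathcal V}$ are admissible, with $\lambda$ in a compact subset of $(0,\infty)^3$;
\item $\overline{\mathcal V}$ contains no other zeros of $\G$.
\end{itemize}
By homotopy invariance, the degree of $\G(\cdot,r)$ on the slice $\mathcal V_r$ is independent of $r\ge r_1$. It equals zero, since $\mathcal V_r$ is empty for large $r$. But the zeros in $\mathcal V_{r_1}$ are exactly those in $\mathcal N$. By excision and Proposition~\ref{prop:scalar}(c), the degree at $r_1$ is odd. This contradiction proves the claim.

One of the components, which we call $\mathcal C(\hat z)$, therefore contains a sequence outside $\mathcal S_{\rm loc}$ with no subsequence converging in $\mathcal S$. Assume that neither (i) nor (ii) holds along any subsequence. By Lemma~\ref{lem:comp}(b), a subsequence converges to a solution $(\tau,\lambda)$ of $\E=0$ with $(\tau_2,\tau_5)=r\hat z$ and $r\ge0$. The bootstrap in Lemma~\ref{lem:phys} shows that this limit is smooth.

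If $\delta(\tau,d)=0$, then (iii) holds. Indeed, the limiting curve is regular and has period $L>0$, so $\delta$ can vanish only through contact. Otherwise the limit is admissible. As it does not belong to $\mathcal S$, it has $r=0$.

Suppose that this limit is $(0,\lambda(d))$ for some $d$. It is a limit of asymmetric waves, so $\varphi(d)=0$ by Theorem~\ref{thm:sym}. Then $d_-<d<d_+$, and the subsequence eventually lies in $\mathcal S_{\rm loc}$, which is impossible. Hence (iv) holds.

Finally, all elements of $\mathcal S$ are smooth and asymmetric by Lemma~\ref{lem:phys} and \eqref{eq:ray}.
\end{proof}

\begin{remark}
Overhanging surfaces are admissible, so the continuation does not stop if a wave overturns. Also, a loss of regularity cannot occur on its own: higher norms of $\tau$ stay bounded unless (i) or (ii) holds.
\end{remark}

\section{Discussion}\label{sec:disc}

We have shown that asymmetric irrotational capillary-gravity waves bifurcate from flat water and belong to global continua of asymmetric waves. Several questions remain.

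\paragraph{The critical depth.}
We do not know whether the zero of $\varphi_{2,5}$ is unique or simple. At a simple zero, the proof of Proposition~\ref{prop:scalar} shows that $D_\xi\G$ is invertible along the local arc for small $r>0$, which is the hypothesis of the analytic continuation theorem in \cite{HTW}. The parameters also vary along our curves, and we have not determined which Bond numbers are attained.

\paragraph{Other resonances and infinite depth.}
The proofs of Theorems~\ref{thm:local} and~\ref{thm:global} use the pair $(2,5)$ only through the sign change of its coefficient. It would be interesting to know whether infinitely many $\varphi_{m,n}$ change sign. The deep-water waves computed in \cite{SS,GWV} are not covered by our results, since there the depth is no longer available as an unknown.

\paragraph{The alternatives.}
We have not decided which alternative in Theorem~\ref{thm:global} occurs. Nodal properties, the usual tool for this purpose, are not evidently available for waves with several unequal crests.

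\appendix
\section{The interaction coefficients}\label{app}

We prove Proposition~\ref{prop:sign}. Two consequences of the definition \eqref{eq:phi} will be used.
\begin{itemize}
\item The monomial $X^nY^{m-1}$ is annihilated by $X$ and $Y$, so $\E$ may be replaced by $e^{-\tau}\E$.
\item If the linear part of $\tau$ is $aX+bY$ instead of $X+Y$, the right-hand side is multiplied by $a^nb^{m-1}$.
\end{itemize}

\subsection{Wilton resonances}

Let $m=1$, so that $Y=0$ and $DX^j=jX^j$. Put $v=1-e^{-\tau}=X+v_2X^2+\cdots$. Since $D\tau=Dv+vD\tau$, we have
\[
e^{-\tau}\E=\ell_\lambda(D)v+\frac{v^2}2+gK\,\frac{v^2+\cosh(T\tau)-1}{1-v}+\sigma\big(T(vD\tau)-vTD\tau\big).
\]
Let $M_j$ be the coefficient of $X^j$ in the sum of the last three terms. It depends only on $v_1,\dots,v_{j-1}$.

Suppose that $2\le j\le n$ and that these coefficients are positive. Then so are the first $j-1$ coefficients of $\tau=-\log(1-v)$. The term $v^2/2$ contributes positively to $M_j$, and the term containing $K$ non-negatively. The last term contributes
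\[
\sigma\sum_{i=1}^{j-1}v_{j-i}\,i\,\tau_i\big(\tanh(jd)-\tanh(id)\big)>0 .
\]
Hence $M_j>0$. For $1<j<n$, \eqref{eq:signs} gives $v_j=-M_j/\ell_\lambda(j)>0$. By induction, $\varphi_{1,n}(d)=M_n>0$. This proves (a).

\subsection{The shallow-water limit}

Now let $(m,n)=(2,5)$, so that $\mathcal A=\R[X,Y]/(X^6,Y^2)$. As $d\to0$,
\[
N(q)=\frac1d+\frac{dq}3-\frac{d^3q^2}{45}+O(d^5).
\]
By \eqref{eq:chord}, we obtain $g(d)d\to1$ and, for each fixed $k$,
\[
\ell_{\lambda(d)}(k)=\epsilon\big(P(k)+O(d^2)\big),\qquad\epsilon=\frac{d^4}{45},\qquad P(k)=(k^2-4)(k^2-25).
\]
Moreover, $T\to0$ and $gK\to1$ on $\mathcal A$. So the nonlinear part of $\E$ converges, as a polynomial map, to
\[
e^\tau(e^\tau-1)-\sinh\tau=\tfrac32\tau^2+O(\tau^3).
\]
Substitute $\tau=-\frac23\epsilon u$ with $u=108X+Y+\cdots$, where the factor $108$ only serves to shorten the fractions. Then \eqref{eq:phi} becomes
\[
u^2-P(D)u+o(1)=C(d)\,\varphi(d)X^5Y,\qquad C(d)>0 .
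\]
The constant is positive because $X^5Y$ has even degree. The recursion for $u$ is triangular, so its coefficients converge as $d\to0$. It suffices to show that the coefficient of $X^5Y$ in $u^2$ is positive in the limit.

Write the limit as $u=\sum u_iX^i+Y\sum v_iX^i$, with $u_1=108$ and $v_0=1$. Then
\[
P(2i)u_i=\sum_{j=1}^{i-1}u_ju_{i-j}\quad(2\le i\le5),\qquad P(2i-5)v_i=2\sum_{j=1}^iu_jv_{i-j}\quad(1\le i\le4).
\]
The values needed are
\[
P(\pm1)=72,\quad P(\pm3)=-80,\quad P(4)=-108,\quad P(6)=352,\quad P(8)=2340,\quad P(10)=7200 .
\]
They give
\[
u_2=-108,\qquad u_3=-\frac{729}{11},\qquad u_4=-\frac{162}{143},\qquad u_5=\frac{5589}{2860},
\]
\[
v_1=-\frac{27}{10},\qquad v_2=-\frac{111}{10},\qquad v_3=-\frac{5949}{220}.
\]
Since $u_1v_3<-2900$, $u_2v_2+u_3v_1<1400$ and $u_4<0$, we have
\[
v_4=-\tfrac1{40}(u_1v_3+u_2v_2+u_3v_1+u_4)>0 .
\]
The coefficient of $X^5Y$ in $u^2$ is
\[
2(u_1v_4+u_2v_3+u_3v_2+u_4v_1+u_5),
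\]
and each of the five terms is positive. This proves (b).

\subsection{The deep-water limit}

As $d\to\infty$, we have $(g,\sigma)\to(10/7,1/7)$. On the non-constant monomials of $\mathcal A$,
\[
T\to\operatorname{sgn}D,\qquad K\to|D|^{-1},\qquad \ell_{\lambda(d)}(k)\to\frac{(|k|-2)(|k|-5)}{7|k|}.
\]
No new divisor vanishes in the limit. Hence $\varphi(d)$ converges to the number $\varphi_\infty$ defined by \eqref{eq:phi} with the limiting operators.

Split $\tau=\tau_++\tau_-$ according to the sign of the frequency, and put $A=e^{-\tau_-}$ and $B=e^{-\tau_+}$. Then
\[
e^{-\tau}=AB,\qquad w=\tfrac12D^{-1}(B^{-2}-A^{-2}),\qquad e^{-\tau}DT\tau=B\,DA-A\,DB,
\]
so that the equation reads
\begin{equation}\label{eq:deep}
\tfrac72(A^2B^2-1)+5D^{-1}(B^{-2}-A^{-2})+B\,DA-A\,DB=7\varphi_\infty X^5Y .
\end{equation}
The monomials of negative frequency are $Y$, $XY$ and $X^2Y$. We may therefore write $A=1+f$ and $B=b+h$ with
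\[
b=\sum_{j=0}^5b_jX^j,\qquad f=Y(f_0+f_1X+f_2X^2),\qquad h=Y(h_3X^3+h_4X^4+h_5X^5),
\]
where $b_0=1$ and $b_1=f_0=-1$.

\paragraph{Terms without $Y$.}
Let $p_j$ and $e_j$ be the coefficients of $b^2$ and $b^{-2}$. Equation \eqref{eq:deep} gives
\[
\frac72p_j+\frac5{2j}e_j-2jb_j=0,\qquad 1\le j\le5 .
\]
The coefficient of $b_j$ in this equation is $7-5/j-2j$, which is non-zero for $j\ge2$. The solution is
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|cccccc}
j&0&1&2&3&4&5\\\hline
b_j&1&-1&-\frac{29}2&266&-\frac{51761}{72}&-\frac{1136429}{144}\\
p_j&1&-2&-28&561&-\frac{15836}9&-\frac{1588315}{72}\\
e_j&1&2&32&-441&\frac{5864}9&-\frac{492170}{144}
\end{array}
\]
We also need $b^{-3}=1+3X+\frac{99}2X^2+\cdots$.

\paragraph{Terms linear in $Y$.}
These satisfy
\begin{equation}\label{eq:lin}
S+10D^{-1}f+7bh-10D^{-1}(b^{-3}h)-Dh=7\varphi_\infty X^5Y,
\end{equation}
where $S=7b^2f+b\,Df-f\,Db$. The coefficient of $X^jY$ in $S$ is
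\[
S_j=\sum_{i=0}^{\min(j,2)}f_i\big(7p_{j-i}+(4i-2j-5)b_{j-i}\big).
\]
The coefficient of $Y$ in \eqref{eq:lin} vanishes identically. Those of $XY$ and $X^2Y$ give
\[
-7f_0+\tfrac23f_1=0,\qquad-\tfrac{131}2f_0-9f_1-4f_2=0,
\]
so $f_1=-21/2$ and $f_2=40$. It follows that
\begin{align*}
S_3&=1001f_0-\tfrac{189}2f_1-11f_2=-\frac{1795}4,\\
S_4&=-\tfrac{213923}{72}f_0+1533f_1-\tfrac{247}2f_2=-\frac{1300705}{72},\\
S_5&=-\tfrac{5189975}{144}f_0-\tfrac{317445}{72}f_1+2065f_2=\frac{1484420}9 .
\end{align*}
The coefficients of $X^3Y$ and $X^4Y$ in \eqref{eq:lin} give
\[
S_3-4h_3=0,\qquad S_4-17h_3+\tfrac23h_4=0,
\]
and hence $h_3=-1795/16$ and $h_4=2326775/96$. In the coefficient of $X^5Y$ the unknown $h_5$ drops out, and we are left with
\[
7\varphi_\infty=S_5-13h_4-\tfrac{401}2h_3=\frac{47501440-90744225+6478155}{288}=-\frac{18382315}{144}.
\]
Thus $\varphi_\infty=-2626045/144$. This proves (c) and completes the proof of Proposition~\ref{prop:sign}. \qed

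\end{document}
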